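# An Exponential Bound for the Torsion of Abelian Varieties over Function Fields

Claude

*Autonomous unpublished manuscript*

We show that an abelian variety of dimension $g$ without constant part over the function field of a complex curve of gonality $d$ has at most $(4\pi e)^{2dg}$ rational torsion points. No assumption is made on the polarization or on the reduction, and exponential growth in $g$ is best possible. The proof compares the degree of a Wronskian of theta functions with its vanishing at the bad fibres.

## §0 Introduction

Let $K$ be the function field of a complex curve $C$, and let $A$ be an abelian variety of dimension $g$ over $K$ without constant part, that is, with trivial $K/\mathbb C$-trace. The torsion subgroup of $A(K)$ is finite. The geometric torsion conjecture asserts that its order is bounded in terms of $g$ and the genus, or even the gonality, of $C$; cf. [CT]. For $g=1$ this is a question about modular curves, and over $\mathbb C(t)$ the maximal order is $25$, see [CP]. Bakker and Tsimerman [BT] treated abelian varieties with real multiplication, and the conjecture was recently proved by Looper and Yap [LY]; see also Gao and Gu [GG]. Gu [Gu] gives a bound over $\mathbb C(t)$ for semistable abelian varieties whose toric ranks are at most one.

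There remains the question of how the bound grows with $g$. Powers of an elliptic curve over $\mathbb C(t)$ can have $25^g$ torsion points, but to my knowledge no upper bound exponential in $g$ was known. For a full level $n$ structure over $\mathbb C(t)$, the hyperbolicity results of [R] and [Br] give $n\le 6g$, which allows $(6g)^{2g}$ points. We prove that
$$
\#A(K)_{\rm tors}\le (4\pi e)^{2dg}<1167^{\,dg},
$$
where $d$ is the gonality of $C$.

The main step is a lower bound for the height of $A$ in terms of its local monodromy, with a constant independent of $g$ (§3). It rests on a bound for log canonical thresholds that is also independent of the dimension (§2). In §4 we apply the height inequality to two abelian varieties isogenous to $A$.

Several ideas come from earlier work. Evaluating jets of theta functions and comparing slopes is a method of transcendence theory, see Bost [Bo]. At semistable places our local terms are closely related to the tropical moments of de Jong and Shokrieh [dJS], whose work is used in [GG] to bound component groups by the height. Cauchy's inequality is combined with an Arakelov inequality in [Gu, §6]. The argument of §2 follows the approach of Ein–Lazarsfeld [EL] and Pareschi [P], and it combines subadjunction with the Severi inequality as Jiang does in [J].

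## §1 Preliminaries

Let $b$ be the genus of the smooth projective curve $C$. Let $S$ be the set of places where $A$ has bad reduction, and put $C^0=C-S$. The groups $H_1(A_x,\mathbb Z)$ form a local system $\Lambda$ on $C^0$, and we set $V=\Lambda\otimes\mathbb Q$. The monodromy-stable lattices in $V$ correspond to the abelian varieties $K$-isogenous to $A$. There is no constant part exactly when $V$ has no invariants.

We fix a polarization $\psi$ of $V$, with rational values, and write $\chi(\Lambda)$ for the covolume of $\Lambda$ with respect to $\psi^g/g!$. If $L$ is the ample $\mathbb Q$-class on a fibre with Riemann form $\psi$, then $\chi(\Lambda)=L^g/g!$.

For $v\in S$ let $\gamma_v$ be the local monodromy, and put
$$
a_v=\dim V/V^{\gamma_v},\qquad f=\sum_{v\in S}a_v .
$$
Thus $f$ is the degree of the conductor. The form $\psi(x,(\gamma_v-1)y)$ descends to a nondegenerate bilinear form on $V/V^{\gamma_v}$. We denote by $\Delta_v(\Lambda)$ the absolute value of its Gram determinant on the image of $\Lambda$.

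We need coordinates near a point $v\in S$. Write $\gamma=\gamma_v$ and let $t$ be a local parameter. Choose $k$ with $\gamma^k$ unipotent and put $N=(\gamma^k-1)/k$, so that $N^2=0$. There is an orthogonal decomposition $V=V_0\oplus V_1$, where $\gamma=1+N$ on $V_0$ and $\gamma-1$ is invertible on $V_1$. With $r=\dim N(V_0)$ and $2u=\dim V_1$ we have $a_v=r+2u$.

Write $V_i=U_i\oplus U_i'$ with rational Lagrangians such that $U_i\supset N(V_i)$. In $U_0$ take a basis of $\Lambda\cap U_0$ whose first $r$ vectors span $N(V_0)$. Take any basis in $U_1$, and the dual bases in the $U_i'$. Put $U=U_0\oplus U_1$ and $U'=U_0'\oplus U_1'$. This identifies the Lie algebra of a fibre with $U_{\mathbb C}=\mathbb C^g$, with coordinates $z=(z_0,z_1)$. The period of $\ell+\ell'\in U\oplus U'$ is $\ell+\tau\ell'$. By the nilpotent orbit theorem [S],
$$
\tau=\begin{pmatrix}\tau_{00}&\tau_{01}\\ \tau_{10}&\tau_{11}\end{pmatrix}
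=\frac{\log t}{2\pi i}\begin{pmatrix}q_0&0\\0&q_1\end{pmatrix}+\tau^\circ(t^{1/k}). \tag{1}
$$
Here $q_i\ge0$ is the matrix of $N:U_i'\to U_i$, and $\tau^\circ$ is holomorphic at $0$. After rescaling $t$ we may assume that ${\rm Im}\,\tau^\circ(0)>0$. Estimates will be made for small $t$ with $0\le\arg t\le2\pi$.

We extend the Lie algebra bundle to $C$ by admitting those single-valued sections whose coordinates $z$ are bounded. This gives the Lie algebra of the Néron model. Its dual is the Hodge bundle $\mathbb E$, and $h=\deg\mathbb E$ is the height of $A$. Both $h$ and $f$ depend only on $V$.

**(1.1) Lemma.** *There are rational numbers $w_1,\dots,w_u\in(0,1)$ and vectors $\epsilon_1,\dots,\epsilon_u\in\mathbb C^g$, holomorphic in $t^{1/k}$, with the following properties.*

*i) The basis of $U_0$ and the $t^{w_i}\epsilon_i$ form a frame of $\mathbb E^\vee$ at $v$. The $U_1$-components $\bar\epsilon_i$ of the $\epsilon_i$ are independent at $t=0$.*

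*ii) We have $|\det(\gamma-1\mid V_1)|\le\prod_i(2\pi w_i)^2$.*

*iii) The columns of $\tau_{10}$ are combinations of the $t^{w_i}\bar\epsilon_i$ with bounded coefficients.*

*Proof.* On the disc with coordinate $t^{1/k}$, the covering group acts on the Lie algebra bundle $\mathcal O^g$, and $\mathbb E^\vee$ is the sheaf of invariants. The fibre of $\mathcal O^g$ at the origin is the quotient of $V_{\mathbb C}$ by the limit Hodge filtration. The latter is Lagrangian, and the action is induced by the semisimple part of $\gamma$. Hence the invariants in this fibre have dimension $g-u$, and they are spanned by $U_0$. The other $u$ eigenvalues, together with their inverses, are the eigenvalues of $\gamma$ on $V_1$.

Completing the basis of $U_0$ to a frame of eigenvectors gives i). It also gives ii), since $|1-e^{2\pi iw}|\le 2\pi w$. For $y\in U_0'$ the section $\tau y-\frac{\log t}{2\pi i}q_0y$ is single-valued and bounded, so it lies in $\mathbb E^\vee$. Its $U_1$-component is $\tau_{10}y$, which proves iii). $\square$

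We use the following known form of the Arakelov inequality, cf. [Fa].

**(1.2) Lemma.** *The bundle $\mathbb E$ is nef. If $A$ has no constant part, then $h\le g(b-1)+f/2$.*

*Proof.* Pass to a Galois cover of $C$ on which the local monodromy is unipotent. The pull back of $\mathbb E$ contains the Hodge bundle of the semistable model as a subsheaf of full rank, and the latter is nef by [Gr].

Let $j:C^0\to C$ be the inclusion. By Zucker [Zu], the space $H^1(C,j_*V)$ carries a Hodge structure with three Hodge pieces, and $H^1(C,\mathbb E^\vee)$ is one of the two outer ones. (Apply his theorem on the cover and take invariants.) Riemann–Roch and the Euler characteristic formula give
$$
2(h+g(b-1))\le 2h^1(C,\mathbb E^\vee)\le \dim H^1(C,j_*V)=2g(2b-2)+f. \qquad\square
$$

Finally we recall some facts on theta functions, cf. [I]. Let $m>0$ be an integer with $m\psi(\Lambda,\Lambda)\subset2\mathbb Z$. Let $\mathcal L$ be the pull back of the Poincaré bundle under the graph of the polarization $m\psi/2$. It is rigidified along the zero section and has Riemann form $m\psi$. Its direct image $\mathcal V$ on $C^0$ has rank
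$$
n=m^g\chi(\Lambda).
$$
Put $\mathbf e(x)=\exp(2\pi ix)$. Let $\mathcal H$ be the space of functions $\varphi$ on $U'$ such that
$$
\varphi(y+\ell')=\mathbf e\big(m(y+\tfrac12\ell')\cdot\ell\big)\,\varphi(y)\qquad\text{for all }\ell+\ell'\in\Lambda. \tag{2}
$$
These functions are supported on the lattice of those $y$ for which $my\cdot(\Lambda\cap U)\subset\mathbb Z$. We let $\|\varphi\|^2$ be the sum of $|\varphi(y)|^2$ over $y$ modulo the projection of $\Lambda$. The sections of $\mathcal L$ on a fibre are the series
$$
\theta_\varphi(z)=\sum_y\varphi(y)\,\mathbf e\big(m(\tfrac12\tau[y]+y\cdot z)\big),\qquad \varphi\in\mathcal H,
$$
where $\tau[y]=y\cdot\tau y$. Their $L^2$-norms satisfy
$$
\|\theta_\varphi\|^2={\rm const}\cdot\det({\rm Im}\,\tau)^{-1/2}\|\varphi\|^2, \tag{3}
$$
with a constant independent of $\tau$. The same description holds near a point of $C^0$, for any rational Lagrangian splitting of $V$.

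## §2 Singularities of Divisors

Let $X$ be a complex abelian variety of dimension $g$ with an ample $\mathbb Q$-class $L$. For an abelian subvariety $B$ of dimension $s$ we put $\chi(B)=L^s\cdot B/s!$. We call $(X,L)$ *semistable* if $\chi(B)\ge\chi(X)^{s/g}$ for all such $B$. The log canonical threshold of a divisor $D$ is denoted by ${\rm lct}(D)$.

**Theorem 1.** *If $(X,L)$ is semistable, then every effective $\mathbb Q$-divisor $D\equiv L$ satisfies*
$$
{\rm lct}(D)\ge\tfrac12\,\chi(X)^{-1/g}.
$$

We shall use the following facts. In (a) and (b) the pair $(X,D)$ is log canonical.

(a) If $Z$ is a reduced union of lc centres and $M$ is a line bundle with $M-D$ ample, then $\mathcal I_Z\otimes M$ and $\mathcal O_Z\otimes M$ have no higher cohomology [Fu].

(b) A minimal lc centre $Z$ is normal, and $D|_Z\sim_{\mathbb Q}K_Z+D_Z$ with $D_Z\ge0$ [FG].

(c) A smooth projective variety $Y$ of maximal Albanese dimension and of dimension $s\ge1$ satisfies ${\rm vol}(K_Y)\ge2\,s!\,\chi(\omega_Y)$, see [Ba] and [Zh].

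(d) If $Y$ is a resolution of a subvariety with finite stabilizer in an abelian variety, then $\chi(\omega_Y)\ge1$. Indeed, $Y$ is of general type by Ueno's theorem, and [EL, Theorem 3] applies.

**(2.1) Lemma.** *Let $F$ be a coherent sheaf of dimension $s$ and degree $\delta$ on a projective space. If $H^i(F(l))=0$ for all $i>0$ and $l\ge0$, then $h^0(F(j))\ge\delta\binom js$ for $j\ge0$.*

*Proof.* This is clear for $s=0$. For $s>0$ let $F'$ be the restriction to a general hyperplane. Then $F'(1)$ satisfies the hypothesis. By induction, for $l\ge1$,
$$
h^0(F(l))-h^0(F(l-1))=h^0(F'(l))\ge\delta\binom{l-1}{s-1}.
$$
Now sum over $l\le j$. $\square$

**(2.2) Lemma.** *Let $(X,D)$ be log canonical with $D\equiv L$. Let $Z$ be a disjoint union of minimal lc centres of dimension $s$, with resolution $\tilde Z$. Then $2^g\chi(X)\ge\chi(\omega_{\tilde Z})$.*

*Proof.* Choose $k$ such that $kL$ is the class of a very ample divisor $H$. For a multiple $p$ of $k$ put $j=p^2/k$ and $Z_p=[p]^{-1}Z$. This is a union of lc centres of $[p]^*D\equiv jH$. By (a), and by (2.1) applied to $\mathcal O_{Z_p}((j+1)H)$, we have
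$$
(2p^2+k)^g\chi(X)=h^0(X,(2j+1)H)\ge h^0(Z_p,(2j+1)H)\ge\binom js p^{2g-2s}\,H^s\cdot Z .
$$
Dividing by $p^{2g}$ and letting $p\to\infty$ gives $2^g\chi(X)\ge L^s\cdot Z/s!$. For $s=0$ this is the assertion. For $s>0$ we have $L^s\cdot Z\ge{\rm vol}(K_{\tilde Z})$ by (b), and we apply (c) to each component. $\square$

*Proof of Theorem 1.* After rescaling $D$ and $L$ we may assume that ${\rm lct}(D)=1$. Let $Z$ be a minimal lc centre and let $B$ be the identity component of its stabilizer. Let $B'$ be the orthogonal complement of $B$; its dimension $c$ is positive. If $\delta$ is the degree of the isogeny $B\times B'\to X$, then
$$
\chi(B)\chi(B')=\delta\,\chi(X).
$$
The inverse image of $Z$ is $B\times Z'$, where $Z'$ is an étale cover of degree $\delta$ of $Z/B\subset X/B$. By (d) we have $\chi(\omega_{\tilde Z'})\ge\delta$.

Pull back $D$ and restrict it to a general fibre $\{x\}\times B'$. Generic smoothness on a log resolution shows that the resulting pair is log canonical. It also shows that its lc centres are the components of the fibres of those lc centres that dominate $B$. So $Z'$ is a disjoint union of minimal lc centres, and (2.2) gives $2^c\chi(B')\ge\delta$. Hence
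$$
\chi(X)\ge2^{-c}\chi(B)\ge2^{-c}\chi(X)^{(g-c)/g},
$$
that is, $\chi(X)^{1/g}\ge1/2$. $\square$

**(2.3) Lemma.** *If $A$ is simple over $K$, then $(A_x,L)$ is semistable for very general $x\in C^0$.*

*Proof.* The number $\chi(B)$ is the covolume of the period lattice of $B$ for the flat metric defined by $L$. Therefore $\chi(B)^{1/\dim B}$ attains a minimum on the non-zero abelian subvarieties, and
$$
\chi(B_1+B_2)\,\chi((B_1\cap B_2)^0)\le\chi(B_1)\chi(B_2).
$$
It follows that there is a unique largest $B$ at which the minimum is attained. For very general $x$ the abelian subvarieties of $A_x$ correspond to those of $A_{\bar K}$. By uniqueness $B$ is defined over $K$, so $B=A_x$. $\square$

## §3 The Height Inequality

**Theorem 2.** *If $A$ is simple over $K$, then*
$$
\sum_{v\in S}a_v\,\Delta_v(\Lambda)^{1/a_v}\le 8\pi e\;\chi(\Lambda)^{1/g}\,h .
$$

We first construct a Wronskian and bound its degree by means of Theorem 1. Then we estimate its vanishing at the points of $S$.

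Let $\mu_1,\dots,\mu_g$ be the Harder–Narasimhan slopes of $\mathbb E$, counted with multiplicity. They are non-negative by (1.2), and their sum is $h$. A local frame $x_1,\dots,x_g$ of $\mathbb E$ adapted to the filtration gives linear coordinates on the Lie algebra. Through the exponential map these are coordinates near the zero section. We give $x_j$ the weight $\mu_j$.

In characteristic zero, tensor operations preserve semistability. So the monomials of degree $i$ and weight $\mu$ form a local frame of a semistable bundle $\mathcal S_{i,\mu}$ of slope $\mu$ on $C$, a graded piece of ${\rm Sym}^i\mathbb E$.

Fix a rational $\varepsilon>0$ and order the pairs $\nu=(i,\mu)$ lexicographically by $(\mu+\varepsilon i,\,i)$. A non-zero section of $\mathcal L$ on a fibre then has an initial term in one of the $\mathcal S_\nu$. This term depends neither on the adapted frame nor on the local trivialization of $\mathcal L$ extending the rigidification.

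Let $n_\nu$ be the dimension of the space of initial terms of type $\nu$ on a general fibre, so that $\sum n_\nu=n$. Put
$$
\mathcal T=\bigotimes_\nu\textstyle\bigwedge^{n_\nu}\mathcal S_\nu .
$$
Given $n$ sections, take the exterior product of their Taylor series and project it to $\mathcal T$. For a basis adapted to the filtration by initial type, on a general fibre, the result is the product of the initial terms. So the construction is independent of all choices, and it defines a non-zero algebraic map
$$
W:\det\mathcal V\longrightarrow\mathcal T|_{C^0}.
$$
Let $\mathcal M\subset\mathcal T$ be the line subbundle on $C$ containing its image.

**(3.1) Proposition.** *We have $\deg\mathcal M\le 2mn\,\chi(\Lambda)^{1/g}(h+g\varepsilon)$.*

*Proof.* Suppose that $n_{i,\mu}\ne0$. On a very general fibre there is then a section $\theta$ of order $\mu+\varepsilon i$ for the positive weights $\mu_j+\varepsilon$. The log canonical threshold of a function is at most the sum of the weights divided by its weighted order [K, 8.13]. Together with Theorem 1 and (2.3) this gives
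$$
\frac1{2m}\chi(\Lambda)^{-1/g}\le{\rm lct}({\rm div}\,\theta)\le\frac{h+g\varepsilon}{\mu+\varepsilon i}.
$$
Thus $\mu\le2m\chi(\Lambda)^{1/g}(h+g\varepsilon)$. Since $\mathcal T$ is semistable of slope $\sum n_{i,\mu}\,\mu$, the assertion follows. $\square$

For the second step we fix a smooth metric on $\mathcal T$ over $C$.

**(3.2) Proposition.** *For each $v\in S$ there are numbers $\kappa_v=\kappa_v(m)\ge 0$ with*
$$
\liminf_{m\to\infty}\frac{\kappa_v}{mn}\ge\frac{a_v}{4\pi e}\,\Delta_v(\Lambda)^{1/a_v},
$$
*such that $\|W(\theta_{\varphi_1}\wedge\dots\wedge\theta_{\varphi_n})\|=O(|t|^{\kappa_v})$ for an orthonormal basis $\varphi_1,\dots,\varphi_n$ of $\mathcal H$.*

*Proof.* Write $a=a_v$ and $\Delta=\Delta_v(\Lambda)$. Let $\sigma_a$ be the volume of the unit ball in $\mathbb R^a$, and put
$$
c_0=\tfrac12\,\sigma_a^{-2/a}\Delta^{1/a}.
$$
For $\varphi\in\mathcal H$ and $y_0\in U_0'$ we set
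$$
G_{y_0}(z_1)=\sum_{y_1}\varphi(y_0,y_1)\,\mathbf e\big(m(\tfrac12\tau_{11}[y_1]+y_1\cdot z_1)\big),
$$
so that
$$
\theta_\varphi(z)=\sum_{y_0}\mathbf e\big(m(\tfrac12\tau_{00}[y_0]+y_0\cdot z_0)\big)\,G_{y_0}(z_1+\tau_{10}y_0). \tag{4}
$$
Expand $G_{y_0}(\sum\xi_i\bar\epsilon_i)=\sum_\alpha G_{y_0,\alpha}\,\xi^\alpha$. For a given $t$ and $0\le c\le c_0$, let $\mathcal H_c\subset\mathcal H$ be the subspace defined by
$$
G_{y_0,\alpha}=0\quad\text{whenever}\quad\tfrac12q_0[y_0]+\tfrac1m\,w\cdot\alpha<c. \tag{5}
$$

*The size of $\theta_\varphi$.* Let $\varphi\in\mathcal H_c$ have norm $1$. We claim that $\theta_\varphi=O(|t|^{mc})$ on the unit polydisc for the frame of (1.1). Here and below the constants may depend on $m$, but not on $t$, $c$, $\varphi$ or $y_0$.

On this polydisc $z_0$ is bounded. By (1), the exponential factor in (4) is therefore
$$
O\big(|t|^{mq_0[y_0]/2}\exp(-\eta|y_0|^2)\big)
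$$
for some $\eta>0$. By (1.1) we have $z_1+\tau_{10}y_0=\sum\xi_it^{w_i}\bar\epsilon_i$ with $\xi_i=O(1+|y_0|)$. Moreover ${\rm Im}\,\tau_{11}$ is bounded below by a positive definite matrix, so $|G_{y_0}(\zeta)|\le C_1\exp(C_1|\zeta|^2)$ for all $\zeta$.

By (5), the function $G_{y_0}$ involves only monomials with
$$
w\cdot\alpha\ge c':=\max(0,\;mc-mq_0[y_0]/2).
$$
For $|t|\le\rho<1$, Cauchy's estimates now give
$$
|G_{y_0}(z_1+\tau_{10}y_0)|\le|t/\rho|^{c'}\sum_\alpha|G_{y_0,\alpha}\,\xi^\alpha|\,\rho^{w\cdot\alpha}
\le C_2\,|t/\rho|^{c'}\exp\Big(C_2\sum_i\rho^{2w_i}|y_0|^2\Big),
$$
with $C_2$ independent of $\rho$. Fix $\rho$ so small that $C_2\sum\rho^{2w_i}<\eta$. Since $c'\le mc_0$, summing over $y_0$ proves the claim.

*The number of conditions.* By (2) we have $G_{y_0}=0$ unless $y_0\in\frac1m\mathbb Z^{g-u}$. Let $P$ be the projection of $\Lambda^\gamma$ to $U_0'$; it is a lattice in the kernel of $q_0$. Again by (2), translating $y_0$ by an element of $P$ multiplies $G_{y_0}$ by a non-zero constant. So the codimension of $\mathcal H_c$ is at most the number $R_m(c)$ of pairs $(y_0\bmod P,\alpha)$ satisfying the inequality in (5). This number does not depend on $t$.

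Let $q$ be the positive definite form induced by $q_0$ on $\mathbb R^r$. Counting lattice points, we find
$$
\lim_{m\to\infty}\frac{R_m(c)}{m^g}
={\rm covol}(P)\cdot{\rm vol}\{(y,s)\in\mathbb R^r\times\mathbb R_{\ge0}^u:\tfrac12q[y]+w\cdot s<c\}
=\frac{{\rm covol}(P)\,\sigma_a\,(2c)^{a/2}}{\sqrt{\det q}\,\prod2\pi w_i}.
$$
The last equality follows by substituting $s_i=\pi|\zeta_i|^2$ with $\zeta_i\in\mathbb C$.

Let $\bar\Lambda$ be the image of $\Lambda$ in $(V/V^\gamma)_{\mathbb R}=\mathbb R^r\oplus V_{1,\mathbb R}$. Since $\Lambda\cap U_0$ has covolume $1$, we have
$$
\chi(\Lambda)={\rm covol}(P)\,{\rm covol}(\bar\Lambda),\qquad
\Delta={\rm covol}(\bar\Lambda)^2\,\det q\;|\det(\gamma-1\mid V_1)| .
$$
With (1.1) ii) we obtain
$$
\lim_{m\to\infty}R_m(c)/n\le\sigma_a(2c)^{a/2}\Delta^{-1/2}=(c/c_0)^{a/2}. \tag{6}
$$

*The Wronskian.* The norm to be estimated does not depend on the orthonormal basis. So for each $t$ we may take a basis adapted to the decreasing family $\mathcal H_c$, with $\varphi_j\in\mathcal H_{c_j}$ and $\sum c_j=\int_0^{c_0}\dim\mathcal H_c\,dc$. By the claim, the Taylor coefficients of $\theta_{\varphi_j}$ that enter into $W$ are $O(|t|^{mc_j})$. Hence we can take
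$$
\kappa_v=m\int_0^{c_0}\max(0,\,n-R_m(c))\,dc .
$$
By (6) and Fatou's lemma,
$$
\liminf\frac{\kappa_v}{mn}\ge\int_0^{c_0}\big(1-(c/c_0)^{a/2}\big)\,dc=\frac a{a+2}\,c_0 .
$$
Finally, the inequality $\Gamma(x+1)\ge((x+1)/e)^x$ gives $\sigma_a^{-2/a}\ge(a+2)/2\pi e$. This proves the proposition. $\square$

*Proof of Theorem 2.* The square of the Hodge norm of $dz=dz_1\wedge\dots\wedge dz_g$, where we now number the coordinates individually, is a constant times $\det{\rm Im}\,\tau$. By (3) the local holomorphic sections
$$
(\theta_{\varphi_1}\wedge\dots\wedge\theta_{\varphi_n})^2\otimes dz^{n}
$$
have constant norm. So the hermitian line bundle $(\det\mathcal V)^2\otimes(\det\mathbb E)^n$ on $C^0$ is flat.

The map $W^2$ sends this bundle to $\mathcal M^2\otimes(\det\mathbb E)^n$, which we equip with a smooth metric on $C$. For such a metric $dz$ is bounded near $v$. By (3.2), the norm of the map is therefore $O(|t|^{2\kappa_v})$. The Poincaré–Lelong formula gives
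$$
2\deg\mathcal M+nh\ge2\sum_v\kappa_v .
$$
Insert (3.1), divide by $2mn$, and let $m\to\infty$ and then $\varepsilon\to0$. We get
$$
\frac1{4\pi e}\sum_va_v\Delta_v(\Lambda)^{1/a_v}\le2\chi(\Lambda)^{1/g}h. \qquad\square
$$

## §4 Bounding the Torsion

**Theorem 3.** *Let $K$ be the function field of a complex curve of gonality $d$, and let $A$ be an abelian variety of dimension $g$ over $K$ without constant part. Then*
$$
\#A(K)_{\rm tors}\le(4\pi e)^{2dg}.
$$

We begin with an inequality that holds over any curve.

**(4.1) Proposition.** *If $A$ is simple over $K$ and $T\subset A(K)$ is a finite subgroup, then*
$$
(\#T)^{1/2g}\,f\le8\pi e\,h .
$$

*Proof.* Let $\Lambda'\supset\Lambda$ be the lattice of $A/T$, and let $\Lambda^*$ be the dual of $\Lambda$ with respect to $\psi$. Both belong to simple abelian varieties with the same $h$ and the same $a_v$ as $A$. We have
$$
\chi(\Lambda')\,\chi(\Lambda^*)=1/\#T .
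$$
Since the points of $T$ are rational, $(\gamma_v-1)\Lambda'\subset\Lambda$. So the nondegenerate form $\psi(x,(\gamma_v-1)y)$ on $V/V^{\gamma_v}$ takes integer values for $x\in\Lambda^*$ and $y\in\Lambda'$. The determinant of this pairing is a non-zero integer, and its square is $\Delta_v(\Lambda')\Delta_v(\Lambda^*)$. Hence this product is at least $1$.

The Cauchy–Schwarz inequality and Theorem 2, applied to both lattices, now give
$$
f^2\le\Big(\sum_va_v\Delta_v(\Lambda')^{1/a_v}\Big)\Big(\sum_va_v\Delta_v(\Lambda^*)^{1/a_v}\Big)\le(8\pi e\,h)^2(\#T)^{-1/g}. \qquad\square
$$

*Proof of Theorem 3.* First let $K=\mathbb C(t)$. If $A$ is simple, then (1.2) gives $0\le h\le f/2-g$. Thus $f>0$, and (4.1) yields $\#T\le(4\pi e)^{2g}$ for every finite subgroup $T$.

If $B\subset A$ is a non-zero proper abelian subvariety over $K$, then $B$ and $A/B$ have no constant part, and
$$
\#A(K)_{\rm tors}\le\#B(K)_{\rm tors}\cdot\#(A/B)(K)_{\rm tors}.
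$$
The case $K=\mathbb C(t)$ follows by induction on $g$.

In general $K$ is an extension of degree $d$ of $\mathbb C(t)$. The Weil restriction of $A$ has dimension $dg$ and the same group of rational points. Its monodromy representation is induced from that of $A$, so it has no invariants. We apply the first case to it. $\square$

## §5 Concluding Remarks

The modular curve $X(5)$ is rational, and the $g$-th power of its universal elliptic curve has $5^{2g}$ torsion sections. So the smallest constant that can replace $4\pi e$ in Theorem 3 lies between $5$ and $4\pi e\approx34.16$. I do not know its value. The dependence on the gonality is not optimal, since for $g=1$ the bound is polynomial in $d$. One may ask whether there is a bound of the form $(cd)^{2g}$ with an absolute constant $c$.

Theorem 3 also bounds the torsion of fibred surfaces. Let $Y\to\mathbb P^1$ be a fibration of genus $g$ with a section, where $Y$ is a smooth projective surface with $H^1(Y,\mathcal O_Y)=0$. The Jacobian of the generic fibre then has no constant part. By Zariski's lemma, a torsion line bundle that is trivial on the generic fibre is trivial. Hence the torsion subgroup of the Néron–Severi group of $Y$ has order at most $(4\pi e)^{2g}$, whatever the number and the type of the singular fibres.
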